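\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Chern-Simons Classes of Group Actions on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are smooth circle actions on $S^5$ which have infinite order in $\pi_1(\Diff(S^5))$ but are contractible as loops of homeomorphisms. The examples include the Reeb flows of infinitely many Sasaki-Einstein metrics. An effective action with a three-dimensional fixed set has infinite order whenever the Casson invariant of that set is nonzero. This comes from a localization formula, valid in all odd dimensions and at all loop orders, which expresses the Kontsevich classes of an action through the perturbative Chern-Simons invariants of its fixed set. The formula also gives actions of $SO(d-3)$ on $S^d$, for all odd $d\geq5$, which carry exotic rational homotopy classes of $\Diff(S^d)$.
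\end{abstract}

\maketitle

\noindent{\bf Keywords:} Circle actions, diffeomorphism groups, configuration spaces, Casson invariant, Sasaki-Einstein metrics

\section{Introduction}

A smooth circle action on a closed manifold $M$ is a loop in $\Diff(M)$, and one would like to know when this loop has infinite order. Maeda, Rosenberg and Torres-Ardila \cite{MRT} studied this question for Sasakian $5$-manifolds, using Chern-Simons forms on the loop space $LM$. They singled out $S^5$ as the difficult case and conjectured that $\pi_1(\Diff(S^5))$ is torsion, so that no action on $S^5$ could be detected. Their forms were later found to apply only to isometry groups \cite{MRTc}, and the loops of isometries of $S^5$ found there are linear. The conjecture itself fails, because Watanabe had constructed a nonzero homomorphism $\Theta:\pi_1(\Diff(S^5))\to\Q$ \cite{W1}. His examples come from exotic spheres and from surgery on families, so they leave the question about actions open.

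In this paper, we show that circle actions on $S^5$ can have infinite order. If an effective action $a$ has a three-dimensional fixed set $\Sigma$, we prove that
$$\Theta(a)=6\lambda(\Sigma),$$
where $\lambda$ is the Casson invariant (Thm.~\ref{five}). Every even value of $\lambda$ occurs. We also find infinitely many Sasaki-Einstein metrics on $S^5$ whose Reeb flows have infinite order in $\pi_1(\Diff(S^5))$ and vanish in $\pi_1(\Homeo(S^5))$ (Prop.~\ref{SE}). We know of no earlier example, on any closed manifold, of a circle action with these two properties. No closed form on $LM$ can detect such an action, since the map $M\to LM$ given by its orbits is homotopic to the inclusion of the constant loops.

The Casson formula is the first case of a general one. In place of $LM$ we use configuration spaces of $M$, on which Kontsevich \cite{Kon} defined characteristic classes $Z_n$ of odd-dimensional sphere bundles, with values in a space of trivalent graphs with $2n$ vertices. In dimension three these are numbers, the perturbative Chern-Simons invariants $z_n(\Sigma)$. A contractible $4$-manifold $W$ with boundary $\Sigma$ gives an action of $SO(2k)$ on $S^{2k+3}\cong\partial(W\times D^{2k})$. For the associated sphere bundles we prove
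$$Z_n=z_n(\Sigma)\,e^n,$$
where $e$ is the Euler class (Thm.~\ref{loc}). Informally, each of the $3n$ edges of a graph contributes $e$, and each of the $2n$ vertices contributes $e^{-1}$.

This has two consequences in every odd dimension $d\geq5$ (Thm.~\ref{main}). First, if $\lambda(\Sigma)\neq0$, the action maps a class in $\pi_{d-4}(SO(d-3))$ to an element of infinite order in $\pi_{d-4}(\Diff(S^d))$ which is topologically trivial. Second, for the circle actions in this family, the homotopy class of $BS^1\to B\Diff(S^d)$ determines every real finite type invariant of the fixed set, although the maps to $B\Homeo(S^d)$ are all homotopic. Every nonzero graph is detected by some action (Example~\ref{graphs}).

The argument differs from ordinary equivariant localization in two ways. Configuration spaces have boundary, and the usual degree counts on the boundary fail for equivariant forms. Moreover, Kontsevich's classes need a framing, and our actions preserve none. We handle both problems by using just three vertical vector fields. The dependence on these fields is then removed by the family signature theorem.

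For the three-dimensional theory, see \cite{BC,KT,L1,L2}. For nonvanishing of Kontsevich's classes in higher dimensions, see \cite{W1,W2}, and for the rational homotopy of diffeomorphism groups of discs, see \cite{KRW}. The closest precedent for our method is work of Khoroshkin and Willwacher \cite{KW}, who use equivariant localization to compare configuration space integrals in Euclidean spaces of different dimensions. The actions on $\partial(W\times D^{2k})$ are classical \cite{Hs,Bre}. The Sasaki-Einstein metrics are due to Collins and Sz\'ekelyhidi \cite{CS}, and our proof for them rests on Watanabe's observation that $\Theta$ is determined modulo $\Z[\frac12]$ by a signature.

\medskip

In \S2, we recall the three-dimensional invariants, extend them to sphere bundles with three vertical vector fields, and prove the localization formula. In \S3, we construct the actions, prove the results on diffeomorphism groups, and give examples. Appendix A contains the analysis of boundary faces.

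\medskip

\noindent{\it Notation:} Cohomology has real coefficients unless others are shown. Homology spheres are closed, oriented and integral. $\Diff$ and $\Homeo$ consist of orientation preserving maps. Boundaries are oriented with the outward normal first, and $\int_{E/X}$ is integration over the fiber.

\section{{\bf Chern-Simons Classes on Configuration Spaces}}

\subsection{{\bf Chern-Simons Theory for Homology $3$-Spheres}}

Let $M$ be a homology sphere of odd dimension $d$. Fix $\infty\in M$, and identify a punctured neighborhood of $\infty$ with the complement of a ball in $\R^d$. Set $\check M=M\setminus\infty$. Let $C_m(M)$ be the Fulton-MacPherson compactification of the space of $m$ distinct points $z_1,\dots,z_m\in\check M$ \cite{L1,W2}. It is a compact manifold with corners, and the maps which forget points are smooth. $C_1(M)$ is $\check M$ with a sphere added at infinity.

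The open faces of codimension one are of two types, each indexed by subsets $B\subset\{1,\dots,m\}$.
\begin{itemize}
\item The points of $B$, $|B|\geq2$, collide at $z\in\check M$. This face fibers over the configurations in which $B$ is a single point. The fiber $S_B(T_zM)$ is the space of injections $B\to T_zM$ modulo translations and positive dilations.
\item The points of $B\neq\emptyset$ go to infinity. This face is the product of the configuration space of the other points with the space of injections $B\to\R^d\setminus0$ modulo positive dilations.
\end{itemize}
Thus $\partial C_2(M)$ consists of the sphere bundle of $T\check M$, with its usual orientation, and faces at infinity, on which $z_2-z_1$ has a limiting direction in $S^{d-1}$. The interior of $C_2(M)$ has the homology of $S^{d-1}$, so by duality
\begin{equation}\label{rel}
H^j(C_2(M),\partial C_2(M);\Z)=0\quad\text{unless } j=d+1,\ 2d.
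\end{equation}

Let $\calA_n$ be the real vector space spanned by connected vertex-oriented trivalent graphs with $2n$ vertices, modulo the AS and IHX relations. Below, $\Gamma$ runs over connected trivalent graphs without loops, with vertices labeled $1,\dots,2n$, and with labeled, oriented edges. These data determine a class $[\Gamma]\in\calA_n$ \cite{L1}. For a form $\omega$ of even degree on $C_2(M)$, set
$$\omega_\Gamma=\bigwedge_{\text{edges }ij}\omega(z_i,z_j),\qquad c_n=\frac1{2^{3n}(3n)!\,(2n)!}.$$

Now let $M=\Sigma$ have dimension three, and let $\tau$ be a framing of $\check\Sigma$ which is standard near infinity. It defines a map $\partial C_2(\Sigma)\to S^2$. Let $\alpha$ be the invariant area form on $S^2$ of total area one. Its pullback extends to a closed form $\omega^\Sigma$ on $C_2(\Sigma)$ which is odd under exchange of the two points. Set
$$Z_n(\Sigma,\tau)=c_n\sum_\Gamma[\Gamma]\int_{C_{2n}(\Sigma)}\omega^\Sigma_\Gamma\in\calA_n.$$
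In particular, $Z_1=\frac1{12}[\theta]\int(\omega^\Sigma)^3$, where $\theta$ is the graph with two vertices joined by three edges.

\begin{thm}[\cite{KT,L1,L2}]\label{KT}
Suppose that $\check\Sigma$ bounds a $4$-manifold of signature zero which is a half-space outside a compact set. Suppose also that $\tau$ and the normal vector extend to a framing of this manifold, standard outside a compact set. Then $z_n(\Sigma)=Z_n(\Sigma,\tau)$ depends only on $\Sigma$, and $z_n(S^3)=0$. Moreover:

(i) $\int_{C_2(\Sigma)}(\omega^\Sigma)^3=6\lambda(\Sigma)$.

(ii) Every real finite type invariant of homology spheres is a polynomial in the $z_n$.

(iii) Let $\Sigma_\Gamma$ be the result of surgery on a graph clasper in $S^3$ of shape $\Gamma$, where $\Gamma$ has $2n$ vertices. Then $z_j(\Sigma_\Gamma)=0$ for $j<n$, and $z_n(\Sigma_\Gamma)=\pm[\Gamma]$.
\end{thm}

\subsection{{\bf Chern-Simons Theory for Sphere Bundles}}

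From now on $d=2k+3$, with $k\geq1$.

\begin{defn}\label{based}
(i) A {\it based bundle} over a compact manifold $X$ is a smooth oriented bundle $\pi:E\to X$ whose fiber is a homology $d$-sphere, together with
\begin{itemize}
\item a section $\infty$ and an oriented Euclidean bundle $V\to X$ of rank $d$;
\item a fiberwise identification of a neighborhood of $\infty$ in $E$ with a neighborhood of $\infty$ in the fiberwise one-point compactification $S^V$.
\end{itemize}
Set $\check E=E\setminus\infty$, and let $C_m(E)\to X$ be the bundle of configuration spaces. The vertical tangent bundle of $\check E$ equals $\pi^*V$ near infinity, so it extends to a bundle $T\to E$ with $T|_\infty=V$. Taking directions gives a map $g:\partial C_2(E)\to S(T)$.

(ii) A {\it $3$-frame} $\tau$ is a splitting $T=\R^3\oplus\nu$ which near $\infty$ is pulled back from a splitting $V=\R^3\oplus\xi$.

(iii) An {\it angular form} is a closed $(d-1)$-form $\psi$ on $S(T)$ which has fiber integral one, is odd under the antipodal map, and near $\infty$ is pulled back from $S(V)$. It is {\it special} for $\tau$ if
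$$\psi=\alpha(a/|a|)\wedge U(b/|a|),\qquad (a,b)\in\R^3\oplus\nu.$$
Here $U$ is a Thom form of $\nu$, invariant under $b\mapsto-b$, and $\psi$ is extended by zero across $a=0$.

(iv) A {\it propagator} for $\psi$ is a closed $(d-1)$-form $\omega$ on $C_2(E)$ which is odd under exchange of the two points and restricts to $g^*\psi$ on $\partial C_2(E)$.
\end{defn}

Since $d$ is odd, angular forms exist, and any two differ by $d\eta$ with $\eta$ odd. They can therefore be patched with cutoff functions, and so can Thom forms. By (\ref{rel}) and the Serre spectral sequence,
$$H^j(C_2(E),\partial C_2(E);\Z)=0\quad\text{for } j\leq d.$$
Thus propagators exist, and they are unique up to $d\eta$ with $\eta$ vanishing on the boundary.

The bundle $T$ is stably isomorphic to the vertical tangent bundle $T_vE$. Indeed, for $E=S^V$, both $T\oplus\R$ and $T_vE\oplus\R$ are the pullback of $V\oplus\R$. This isomorphism can be deformed $SO(d)$-equivariantly to the tautological one over any large ball in $V$, and can then be transplanted to every based bundle.

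Let $S_{2n}(T)$ be the bundle with fibers $S_B(T_z)$, $B=\{1,\dots,2n\}$. Set
$$\beta_n(\psi)=c_n\sum_\Gamma[\Gamma]\int_{S_{2n}(T)/E}\psi_\Gamma .$$
This is a form of even degree $2kn+d+1$ on $E$. Its definition makes sense for any oriented bundle of rank $d$.

\begin{lem}\label{faces}
(i) $\beta_n(\psi)$ is closed, and vanishes wherever $\psi$ is special.

(ii) Let $\psi$ be special near $\infty$, and let $\omega$ be a propagator. Let $\mu$ be a form on the $2n$-fold fiber product of $C_1(E)$, and let $\Delta$ be the diagonal map. Then
$$c_n\sum_\Gamma[\Gamma]\int_{\partial C_{2n}(E)/X}\omega_\Gamma\wedge\mu=\pm\int_{\check E/X}\beta_n(\psi)\wedge\Delta^*\mu .$$
\end{lem}

\noindent See Appendix A for the proof.

\begin{defn}
Let $\omega$ be a propagator for a form which is special for $\tau$. The $n^{\rm th}$ {\it Chern-Simons class} of $(E,\tau)$ is
$$Z_n(E,\tau)=\Big[c_n\sum_\Gamma[\Gamma]\int_{C_{2n}(E)/X}\omega_\Gamma\Big]\in H^{2kn}(X)\otimes\calA_n .$$
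\end{defn}

This form is closed by Stokes' theorem and Lemma~\ref{faces} with $\mu=1$. The same argument over $X\times[0,1]$ shows that its class is independent of $U$ and $\omega$. The classes are natural under pullback. For a framed bundle they are Kontsevich's classes.

Let $\tau_0,\tau_1$ be $3$-frames which agree near $\infty$. Set
$$Y=E\times[0,1],\qquad Y_0=(E\times\{0,1\})\cup(\infty\times[0,1]).$$
The two frames give a map $(Y,Y_0)\to(BSO(d),BSO(2k))$. Neither classifying space has odd cohomology, and the kernel of $H^*(BSO(d))\to H^*(BSO(2k))$ is generated by $p_{k+1}$. Hence
\begin{equation}\label{ideal}
H^{\rm even}(BSO(d),BSO(2k))=p_{k+1}\cdot H^*(BSO(d)),
\end{equation}
and we obtain a relative class $p_{k+1}(\tau_0,\tau_1)\in H^{4k+4}(Y,Y_0)$.

\begin{prop}\label{change}
If $p_{k+1}(\tau_0,\tau_1)=0$, then $Z_n(E,\tau_0)=Z_n(E,\tau_1)$ for all $n$.
\end{prop}

\begin{proof}
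Choose an angular form $\psi$ over $Y$ which is special near $Y_0$, and a propagator for it. By Stokes' theorem and Lemma~\ref{faces}, the two classes differ by $\pm\int_{Y/X}\beta_n(\psi)$.

The form $\beta_n(\psi)$ is closed and vanishes near $Y_0$. Its class in $H^*(Y,Y_0)\otimes\calA_n$ is independent of $\psi$, because two choices are joined by a third over $Y\times[0,1]$. The construction is natural for oriented rank $d$ bundles with a $3$-frame over a subspace. Applying it to manifold pairs approximating $(BSO(d),BSO(2k))$, we see that the class is pulled back from (\ref{ideal}). It is therefore a multiple of $p_{k+1}(\tau_0,\tau_1)$.
\end{proof}

\subsection{{\bf Localization}}

Let $G$ be a compact connected Lie group with a representation $G\to SO(2k)$ whose Euler class $e\in H^{2k}(BG)$ is nonzero. Let $G$ act on a homology $d$-sphere $M$, acting near infinity by this representation on the second factor of $\R^3\times\R^{2k}$. Assume:
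\begin{itemize}
\item the fixed set is a homology $3$-sphere $\Sigma$, and $M$ has an invariant $3$-frame $\tau$ which is standard near infinity;
\item a neighborhood of $\check\Sigma$ is equivariantly identified with a neighborhood of $\check\Sigma\times0$ in $\check\Sigma\times\R^{2k}$, compatibly with the orientations and the charts at infinity;
\item on this neighborhood, $\tau$ is given by a framing $\tau_\Sigma$ of $\check\Sigma$, and $\nu=\R^{2k}$.
\end{itemize}

\begin{thm}\label{loc}
For every principal $G$-bundle $P\to X$, the based bundle $E=P\times_GM$ satisfies
$$Z_n(E,\tau)=Z_n(\Sigma,\tau_\Sigma)\,e^n\qquad\text{for all } n\geq1 .$$
\end{thm}

\begin{proof}
$H^*(BG)$ is a polynomial ring. By naturality, we may take $X$ to be a closed oriented manifold which approximates $BG$ so well that multiplication by $e^{2n}$ is injective on $H^{2kn}(X)$.

Let $U$ be a Thom form of $\xi=P\times_G\R^{2k}$, invariant under $-1$ and supported in the unit disc bundle. Write points near the fixed set as $z=(x,y)\in\check\Sigma\times\xi$. Choose a smooth function $r>0$ on $\check\Sigma$, equal to $|x|$ near infinity, such that the closure of $N=\{|y|<2r(x)\}$ lies in the product region. Take the Thom form of $\nu$ to be $U$ over $N$, and let $\psi$ be the resulting special form.

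\medskip
\noindent{\it Step 1: Reduction to a neighborhood of the fixed set.}
The form $\Phi=U(y/r(x))$ is homogeneous of degree zero near infinity, so it extends to a closed form on $C_1(E)$. The fibers of $C_1(E)\to X$ are acyclic, and $\Phi$ restricts to $e$ on a section in the fixed set. Thus $[\Phi]=\pi^*e$. Writing $e$ also for a representing form, we get
$$\Phi(z_1)\cdots\Phi(z_{2n})-e^{2n}=d\mu$$
on the fiber product of $2n$ copies of $C_1(E)$. Since $\psi$ is special, Stokes' theorem and Lemma~\ref{faces} give
\begin{equation}\label{insert}
e^{2n}Z_n(E,\tau)=\Big[c_n\sum_\Gamma[\Gamma]\int_{C_{2n}(E)/X}\omega_\Gamma\wedge\Phi(z_1)\cdots\Phi(z_{2n})\Big].
\end{equation}

\medskip
\noindent{\it Step 2: A normal form for the propagator.}
Let $\calN\subset C_1(E)$ be the open set obtained from $N$ by adding its points at infinity. It is an open disc bundle over $X\times C_1(\Sigma)$. Let $\calU\subset C_2(E)$ be the preimage of $\calN\times_X\calN$, and set $\partial\calU=\calU\cap\partial C_2(E)$.

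Choose a smooth map $\phi:\check\Sigma\to\R^3$ which is the identity near infinity. Let $\rho(x_1,x_2)>0$ be a smooth symmetric function of two distinct points of $\check\Sigma$ with the following behavior. Near the diagonal it is the distance in the metric making $\tau_\Sigma$ orthonormal, and near the faces at infinity it is $|\phi(x_2)-\phi(x_1)|$. Set
$$\omega_0=\omega^\Sigma(x_1,x_2)\wedge U\Big(\frac{y_2-y_1}{\rho(x_1,x_2)}\Big).$$

This extends to a smooth closed odd form on $\calU$. Indeed, it vanishes near points where $|y_2-y_1|/\rho$ tends to infinity. Elsewhere, the blow-up coordinates are directions and ratios of lengths of the vectors $z_1$, $z_2$, $z_2-z_1$, and the $y$-component of each such vector is bounded by a multiple of its $x$-component. So $(x_1,x_2)\in C_2(\Sigma)$ and $(y_2-y_1)/\rho$ are smooth there. By the choice of $\rho$, $\omega_0=g^*\psi$ on $\partial\calU$.

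For any propagator $\omega$, the form $\omega-\omega_0$ therefore defines a class in $H^*(\calU,\partial\calU)$. The map $\calU\to\calN\times_X\calN$ is proper. It is a homeomorphism from $\calU\setminus\partial\calU$ to the complement of the diagonal and the boundary. Contracting the discs, we obtain
$$H^*(\calU,\partial\calU)\cong H^*(X)\otimes H^*(C_2(\Sigma),\partial C_2(\Sigma)).$$
By (\ref{rel}), the last factor lies in degrees $4$ and $6$. Hence
$$\omega=\omega_0+\omega_1+d\eta\quad\text{on }\calU,$$
where $\eta$ vanishes on $\partial\calU$, and $\omega_1$ is a sum of products of forms on $X$ with forms in $(x_1,x_2)$ of degree at least four. By averaging, we may take $\omega_1$ and $\eta$ to be odd.

Let $\chi$ be a symmetric cutoff function, supported in $\calU$ and equal to one near the support of $\Phi(z_1)\Phi(z_2)$. Replacing $\omega$ by the propagator $\omega-d(\chi\eta)$, we may assume that $\omega=\omega_0+\omega_1$ throughout the integrand of (\ref{insert}).

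\medskip
\noindent{\it Step 3: Evaluation.}
The integrand is smooth on a compact manifold with corners, so we may discard the null set on which two of the $x_i$ coincide. Each of the $3n$ edges contributes a form of degree at least two in the $x_i$, and $\check\Sigma^{2n}$ has dimension $6n$. Thus every term containing $\omega_1$ vanishes. What remains is
$$\omega^\Sigma_\Gamma\wedge\bigwedge_{\text{edges }ij}U\Big(\frac{y_j-y_i}{\rho(x_i,x_j)}\Big)\wedge\bigwedge_{i=1}^{2n}U\Big(\frac{y_i}{r(x_i)}\Big).$$
Since $\omega^\Sigma_\Gamma$ has top degree in the $x_i$, these variables can be treated as constants in the other factors. The last product is then a Thom form of $\xi^{\oplus2n}$. The middle product is closed and restricts to $e^{3n}$ on the zero section. So for each fixed $x$, integration over the $y_i$ gives a closed form on $X$ in the class $e^{3n}$.

Pairing with closed forms on $X$ and using Fubini's theorem, we find that (\ref{insert}) equals $Z_n(\Sigma,\tau_\Sigma)e^{3n}$. Now cancel $e^{2n}$.
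\end{proof}

\section{{\bf Chern-Simons Classes and Diffeomorphism Groups of Spheres}}

In \S3.1, we construct actions to which Theorem~\ref{loc} applies. In \S3.2, we remove the dependence on the $3$-frame and the section at infinity, and prove the results valid in all odd dimensions. \S3.3 treats $S^5$, and \S3.4 contains examples.

\subsection{Actions from contractible $4$-manifolds}

Let $W$ be a compact contractible smooth $4$-manifold with boundary $\Sigma$, and fix $\infty\in\Sigma$. Outside a compact set, identify $\check W=W\setminus\infty$ with $\{(x,t)\in\R^3\times[0,\infty)\}$. Extend $t$ to a collar coordinate along $\check\Sigma$, and then to a smooth function $h$ which is positive on the interior of $\check W$. Set
$$\check D_W=\{(w,y)\in\check W\times\R^{2k}:|y|^2\leq h(w)\},\qquad \check M_W=\partial\check D_W .$$
Outside a compact set, the coordinates $(x,y,t-|y|^2)$ identify $\check D_W$ with $\R^d\times[0,\infty)$. Adding a point at infinity gives a compact manifold $D_W$ with boundary $M_W$. The group $SO(2k)$ acts on $y$, and its fixed set in $M_W$ is $\Sigma$. We orient $M_W$ as $\Sigma\times\R^{2k}$.

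$D_W$ is contractible. Its boundary is $(\Sigma\times D^{2k})\cup(W\times S^{2k-1})$, which is simply connected by van Kampen's theorem. So $D_W$ is a disc by the $h$-cobordism theorem, and we have an action
$$a_W:SO(2k)\to\Diff(S^d).$$
For $W=D^4$ we take $\check W$ to be the half-space, and the action is linear.

\begin{lem}\label{frame}
$M_W$ has a $3$-frame $\tau_W$ satisfying the hypotheses of Theorem~\ref{loc}, such that $\tau_\Sigma$ satisfies the hypotheses of Theorem~\ref{KT}. Its three vector fields extend to independent invariant vector fields on $\check D_W$ which are standard near infinity.
\end{lem}

\begin{proof}
Both $\check W$ and its end are contractible, so the standard framing $v_1,\dots,v_4$ of the end extends over $\check W$. In this framing, the inward normal along $\check\Sigma$ is a map $\Sigma\to S^3$. By the Poincar\'e-Hopf theorem its degree is $\pm(\chi(W)-1)=0$. After a compactly supported homotopy, we may therefore assume that the framing is $(\tau_\Sigma,\partial_t)$ on a collar. Then $\tau_\Sigma$ is as in Theorem~\ref{KT}.

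Make the $v_i$ orthonormal, and let $\mathbf n$ be the unit normal to $\check M_W$ in the direction of $(\nabla h,-2y)$. We never have $\mathbf n=-v_4$. This is clear if $y\neq0$, while if $y=0$ then $w\in\check\Sigma$ and $\mathbf n=v_4$. The rotation along the shortest arc from $v_4$ to $\mathbf n$ is thus smooth and equivariant. It takes $v_1,v_2,v_3$ to an invariant $3$-frame $\tau_W$ tangent to $\check M_W$.

On the collar and near infinity, $\nabla h=v_4$, so the rotation fixes $v_1,v_2,v_3$. This gives the required product form. Undoing the rotation across a collar of $\check M_W$ extends the three fields over $\check D_W$.
\end{proof}

For an oriented Euclidean bundle $\xi\to X$ of rank $2k$, let $E_W(\xi)$ be the associated based bundle with fiber $M_W$. By Theorem~\ref{loc},
\begin{equation}\label{formula}
Z_n(E_W(\xi),\tau_W)=z_n(\Sigma)\,e(\xi)^n .
\end{equation}

The following fact is well known \cite{Hs,Bre}.

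\begin{lem}\label{all}
Every effective smooth circle action on $S^5$ with a three-dimensional fixed set is conjugate to some $a_W$.
\end{lem}

\begin{proof}
For each prime $p$, the fixed set of $\Z/p$ is a mod $p$ homology sphere. It has positive even codimension and contains the fixed set $\Sigma$ of the circle, so it equals $\Sigma$. Hence $\Sigma$ is a homology sphere, and the action is free off $\Sigma$.

The orbit space is a simply connected $4$-manifold $W$ with boundary $\Sigma$. The complement of $\Sigma$ is a homology circle generated by an orbit, so $W$ is acyclic by the Gysin sequence. The circle bundle over $W$ and the normal bundle of $\Sigma$ are therefore trivial. Their trivializations can be matched because $H^1(\Sigma;\Z)=0$.
\end{proof}

\subsection{Actions and diffeomorphism groups}

\begin{lem}\label{sig}
Let $X$ be closed. If $E_{W_0}(\xi)$ and $E_{W_1}(\xi)$ are isomorphic by a map which is the identity near $\infty$, then
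$$z_n(\partial W_0)\,e(\xi)^n=z_n(\partial W_1)\,e(\xi)^n\quad\text{for all }n.$$
\end{lem}

\begin{proof}
Identify both bundles with $E$, so that $E$ has two $3$-frames $\tau_0,\tau_1$. By (\ref{formula}) and Prop.~\ref{change}, it suffices to show that $p_{k+1}(\tau_0,\tau_1)=0$. Fiber integration is an isomorphism $H^*(Y,Y_0)\to H^{*-d-1}(X)$, so we must show that the fiber integral of this class vanishes.

Glue the bundles with fibers $\check D_{W_0}$ and $\check D_{W_1}$ to the two ends of $\check E\times[0,1]$. The result is $V\oplus\R$ outside a compact set. Adding a section at infinity gives a bundle $\pi:Q\to X$ of homology $(d+1)$-spheres. As in \S2.2, it has a rank $d+1$ bundle $T_Q$ which is stably isomorphic to $T_vQ$.

By Lemma~\ref{frame}, $T_Q$ has three independent sections outside $\check E\times(0,1)$, and they extend $\tau_0$ and $\tau_1$. The class $p_{k+1}$ lifts uniquely to $H^*(BSO(d+1),BSO(2k+1))$, and this lift restricts to the one in (\ref{ideal}). Therefore
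$$\int_{Y/X}p_{k+1}(\tau_0,\tau_1)=\pm\int_{Q/X}p_{k+1}(T_vQ).$$

The fibers of $Q$ have no middle cohomology, so the family signature theorem \cite{At} gives $\int_{Q/X}L(T_vQ)=0$, where $L$ is the total Hirzebruch class. A class on $Q$ is determined by its fiber integral and its restriction to $\infty$. Hence $L(T_vQ)=\pi^*L(V)$. The Pontrjagin classes are polynomials in the components of $L$, so they are also pulled back from $X$, and their fiber integrals vanish.
\end{proof}

\begin{lem}\label{unbased}
Let $X$ be $S^{2k}$ or $\CP^m$. Let $E_0,E_1$ be based $S^d$-bundles over $X$ with the same $V$, which are isomorphic as smooth oriented bundles. After pullback by a self-map of $X$ of nonzero degree, they are isomorphic by a map which is the identity near $\infty$.
\end{lem}

\begin{proof}
Identify both bundles with $E$. The section $\infty$ and the derivative of the chart at $\infty$ give sections $s_0,s_1$ of a bundle over $X$ whose fiber is the oriented frame bundle of $S^d$. This fiber is homotopy equivalent to $SO(d+1)$. If $s_0$ and $s_1$ are homotopic, the conclusion follows from fiberwise isotopy extension and the uniqueness of tubular neighborhoods.

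The obstructions to a homotopy lie in $H^j(X;\pi_j(SO(d+1)))$ with $j>0$. These groups vanish for odd $j$ and are finite for even $j$. For every $l\geq1$, $X$ has a self-map of nonzero degree which multiplies each positive degree cohomology group by a power of $l$. Pulling back by such a map kills the first obstruction, and we repeat this finitely many times.
\end{proof}

The homeomorphisms of $S^d$ which are orthogonal on a fixed disc around $\infty$ deformation retract to $SO(d)$, by the Alexander trick. Thus
\begin{equation}\label{alex}
\text{every based $S^d$-bundle is topologically isomorphic to $S^V$.}
\end{equation}

\begin{thm}\label{main}
Let $d=2k+3\geq5$, and let $W,W_0,W_1$ be compact contractible $4$-manifolds.

(i) Let $\kappa\in\pi_{d-4}(SO(d-3))$ be the clutching class of $TS^{d-3}$. Then $(a_W)_*\kappa$ vanishes in $\pi_{d-4}(\Homeo(S^d))$. If $\lambda(\partial W)\neq0$, it has infinite order in $\pi_{d-4}(\Diff(S^d))$.

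(ii) Restrict $a_{W_0}$ and $a_{W_1}$ to the scalars $S^1\subset U(k)$. The induced maps $BS^1\to B\Homeo(S^d)$ are homotopic. If the induced maps $BS^1\to B\Diff(S^d)$ are homotopic on $\CP^{kn}$, then
$$z_j(\partial W_0)=z_j(\partial W_1)\quad\text{for } j\leq n.$$
In particular, if they are homotopic on $BS^1$, then the two fixed sets have the same real finite type invariants.
\end{thm}

\begin{proof}
The topological statements follow from (\ref{alex}), applied universally in (ii). In (i), note that $V=\R^3\oplus TS^{2k}$ is trivial.

(i) Suppose that $m(a_W)_*\kappa=0$ with $m\neq0$. Let $\xi$ be the pullback of $TS^{2k}$ by a map of degree $m$, so that $e(\xi)\neq0$. Then $E_W(\xi)$ is a trivial smooth bundle, and so is $E_{D^4}(\xi)=S^V$. By Lemmas~\ref{unbased} and \ref{sig}, $z_1(\partial W)=z_1(S^3)=0$. Hence $\lambda(\partial W)=0$ by Theorem~\ref{KT}(i).

(ii) Here $\xi$ is the sum of $k$ copies of the hyperplane bundle over $\CP^{kn}$, so $e(\xi)^j\neq0$ for $j\leq n$. This remains true after pullback by a self-map of nonzero degree. Now apply Lemmas~\ref{unbased} and \ref{sig}, and Theorem~\ref{KT}(ii).
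\end{proof}

\begin{rem}
For odd $k\geq5$, the space $\pi_{d-4}(\Diff_\partial(D^d))\otimes\Q$ is one-dimensional \cite[Thm.~A]{KRW}. Since $V$ is trivial in (i), the class $(a_W)_*\kappa$ comes from $\Diff_\partial(D^d)$. So in these dimensions the whole space is generated by a compact group action.
\end{rem}

\subsection{Circle actions on $S^5$}

Let $d=5$. Up to normalization, the invariant below is Watanabe's \cite{W1}. We give the construction because we need it for $3$-frames.

A loop in $\Diff(S^5)$ determines an $S^5$-bundle $E\to S^2$. Our convention is that the standard rotation of $\R^2$ gives Euler number one. Choose a based structure and a splitting $V=\R^3\oplus\xi$. The groups $H^j(E,\infty;\Z)$ vanish unless $j=5,7$, so there are two obstructions to a $3$-frame. The first is detected on a fiber, where $T$ is trivial relative to $\infty$. The second vanishes because $\pi_6(SO(5)/SO(2))=0$. Choose a $3$-frame $\tau$, and a propagator $\omega$ for a special form.

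Since $\Omega_7^{SO}=0$, $E$ bounds a compact oriented $8$-manifold $F$. The stable tangent bundle of $F$ restricts on $E$ to $T$, and hence to the $2$-plane bundle $\nu$. This gives a relative Pontrjagin number $p_2(F,\tau)\in\Z[\frac12]$. As $H^3(E;\Z)=H^4(E;\Z)=0$, there is also a number $p_1^2(F)\in\Z$. By the signature theorem and Novikov additivity,
$$\delta(E,\tau)=p_2(F,\tau)-\tfrac17\big(45\sign(F)+p_1^2(F)\big)$$
is independent of $F$. Set
$$\Theta(E)=\int_{C_2(E)}\omega^3-\tfrac14\,\delta(E,\tau).$$

\begin{prop}\label{theta}
$\Theta$ defines a homomorphism $\pi_1(\Diff(S^5))\to\Q$, and
$$\Theta(E)\equiv\tfrac1{28}\big(45\sign(F)+p_1^2(F)\big)\pmod{\Z[\tfrac12]}.$$
\end{prop}

\begin{proof}
Let $X'$ be $S^3$ with finitely many open balls removed, and let $E'\to X'$ be an oriented $S^5$-bundle. Make arbitrary choices on its boundary components $E_i$. We claim that $\sum\Theta(E_i)=0$. With two components this proves independence of the choices, and with three it proves additivity.

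The based structures extend over $X'$, since $\pi_j(S^5)=0$ for $j\leq2$. Extend the special forms to an angular form $\psi$, and the propagators to a propagator $\omega$. On the faces at infinity, $\omega^3$ is pulled back from the $7$-manifold $S(V)$, so it vanishes. Stokes' theorem gives
$$\sum_i\int_{C_2(E_i)}\omega^3=\int_{S(T)}\psi^3=\tfrac14\,p_2(E',\tau).$$
The last equality uses the relation $[\psi]^2=p_2/4$ \cite{BC}. It holds for relative classes by (\ref{ideal}), as in the proof of Prop.~\ref{change}. On the other hand, $H^4(E')=0$, so $\sign(E')=p_1^2(E')=0$. Hence $\sum\delta(E_i,\tau_i)=p_2(E',\tau)$, which proves the claim.

It remains to show that $\int_{C_2(E)}\omega^3$ is an integer. Choose forms $\alpha_1,\alpha_2,\alpha_3$ of total area one supported in disjoint discs in $S^2$. Extend $g^*(\alpha_i\wedge U)$ to closed forms $\omega_i$ on $C_2(E)$. Replacing one factor $\omega$ by $\omega_i$ changes the integral by a boundary term which is divisible by a $5$-form on $S^2$. So $\int\omega^3=\int\omega_1\omega_2\omega_3$.

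Let $A_i\subset\partial C_2(E)$ be the complement of a small neighborhood of the support of $g^*(\alpha_i\wedge U)$. This form represents an integral Thom class in $H^4(\partial C_2(E),A_i)$. By (\ref{rel}), $\omega_i$ represents an integral class in $H^4(C_2(E),A_i)$. The $A_i$ cover $\partial C_2(E)$, so the product of the three classes is an integral class relative to the boundary.
\end{proof}

In (i) below, $\Sigma$ is oriented so that the circle rotates its normal planes positively.

\begin{thm}\label{five}
(i) Let $a$ be an effective smooth circle action on $S^5$ with a three-dimensional fixed set $\Sigma$. Then
$$\Theta(a)=6\lambda(\Sigma).$$
In particular, $a$ has infinite order in $\pi_1(\Diff(S^5))$ if $\lambda(\Sigma)\neq0$.

(ii) Let $f$ be a weighted homogeneous polynomial on $\C^4$, of weights $w_i$ and degree $\ell$, with an isolated singularity whose link is $S^5$. Let $a$ be the weighted circle action on the link, and let $\sigma$ be the signature of the Milnor fiber of $f(v)-t^\ell$ on $\C^5$. If $7\nmid\sigma$, then $a$ has infinite order in $\pi_1(\Diff(S^5))$. If $\sum w_i-\ell$ is even, then $a$ vanishes in $\pi_1(\Homeo(S^5))$.
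\end{thm}

\begin{proof}
(i) By Lemma~\ref{all}, we may assume that $a=a_W$. By (\ref{formula}) and Theorem~\ref{KT}(i), $\int\omega^3=6\lambda(\Sigma)$. Take $F$ to be the associated bundle with fiber $D_W$. It is homotopy equivalent to $S^2$, so $\sign(F)=p_1^2(F)=0$.

The construction in \S2.2, applied to a half-space, stably identifies the vertical tangent bundles of $D_W$ and $\check D_W$, compatibly with the boundary. By Lemma~\ref{frame}, the stable reduction to $\nu$ on $E$ then extends to a reduction to a $3$-plane bundle on $F$. Since $p_2$ lifts to $H^8(BSO,BSO(3))$, we get $p_2(F,\tau_W)=0$. Thus $\delta=0$.

(ii) Let $H\to\CP^1$ be the hyperplane bundle, and set $\mathcal V=\bigoplus H^{w_i}$. Then $f$ is a fiberwise map $\mathcal V\to H^\ell$, and $E$ is the part of $f^{-1}(0)$ in the unit sphere bundle. Let $s$ be the section of $H^\ell$ given by $t^\ell-1$ in the affine coordinate $t$. Its zeros are simple, so
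$$F^\circ=\{v\in\mathcal V: f(v)=s\}$$
is smooth. By weighted rescaling, $F^\circ$ is the interior of a compact manifold $F$ with boundary $\pm E$. The stable tangent bundle of $F$ is pulled back from $\CP^1$, so $p_1^2(F)=0$.

Over the affine line, $F^\circ$ is the variety $F_0=\{f(v)-t^\ell=-1\}$, which is diffeomorphic to the Milnor fiber of $f-t^\ell$ \cite[\S9]{Mi}. Its complement $F_\infty$ is a Milnor fiber of $f$, and is homotopy equivalent to a wedge of $3$-spheres. By the Thom isomorphism, $H_4(F^\circ,F_0)\cong H_2(F_\infty)=0$. So $H_4(F_0)\to H_4(F^\circ)$ is onto. It preserves intersection numbers, and hence $\sign(F)=\sigma$. Now Prop.~\ref{theta} gives
$$\Theta(a)\equiv\pm\tfrac{45}{28}\,\sigma\pmod{\Z[\tfrac12]},$$
which is nonzero if $7\nmid\sigma$.

Finally, $T_vE\oplus\R\oplus H^\ell\cong\mathcal V$ on $E$, so $w_2(V)=\sum w_i-\ell$ modulo $2$. If this vanishes, then $V$ is trivial, and $E$ is topologically trivial by (\ref{alex}).
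\end{proof}

\begin{rem}
We do not know whether $\Theta$ is rationally injective, so we do not prove the converse of (i). An action with $\lambda(\Sigma)=0$ might still have infinite order.
\end{rem}

\subsection{Examples}

\begin{exm}
The Brieskorn sphere $\Sigma(2,3,13)$ bounds a contractible manifold \cite{AK}. It is $\pm\frac12$-surgery on a trefoil, so $|\lambda|=2$. Thus Theorem~\ref{main}(i) produces an element of infinite order for every odd $d\geq5$.

Boundary connected sums of this manifold and its mirror image realize every even value of $\lambda$. Odd values are excluded by Rokhlin's theorem. So the values of $\Theta$ on the actions in Theorem~\ref{five}(i) are exactly the multiples of $12$. In particular, these actions represent infinitely many elements of $\pi_1(\Diff(S^5))$, all of which have the same image in $\pi_1(\Homeo(S^5))$ by (\ref{alex}).
\end{exm}

\begin{exm}\label{graphs}
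We show that the higher invariants in Theorem~\ref{main}(ii) are as nontrivial as possible. The edge orientations below are those used by Watanabe for families, and a related handle decomposition appears in \cite{BW}.

\begin{prop}
Every $\Sigma_\Gamma$ in Theorem~\ref{KT}(iii) bounds a contractible manifold $W_\Gamma$. If $[\Gamma]\neq0$ in $\calA_n$, then for every odd $d\geq5$ the circle action defined by $W_\Gamma$ has $Z_j=0$ for $j<n$, but its smooth bundle over $\CP^{kn}$ is not isomorphic to that of the linear action $a_{D^4}$.
\end{prop}

\begin{proof}
$\Sigma_\Gamma$ is $0$-surgery on a link with one component for each half-edge of $\Gamma$ \cite{Ha}. The three components at a vertex form Borromean rings, and the two components of an edge are clasped along that edge.

Orient the edges so that no vertex is a source or a sink. For example, join a new vertex to all the vertices and follow an Euler tour. Put a dot on the component at the tail of each edge. At most two components at each vertex are dotted, and no two dotted components are clasped, so the dotted components form an unlink. We obtain a $4$-manifold $W_\Gamma$ with boundary $\Sigma_\Gamma$, with $3n$ handles of index one and $3n$ of index two.

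Its fundamental group has a generator $x_c$ and a relation for each edge $c$. If the head of $c$ has one outgoing edge, the relation is $x_c=1$. If it has two outgoing edges $c',c''$, the relation makes $x_c^{\pm1}$ a commutator of conjugates of $x_{c'}^{\pm1}$ and $x_{c''}^{\pm1}$.

Every edge starts a directed path which ends at a vertex of the first kind. Otherwise, every vertex in the set $S$ reachable from its head would have two outgoing edges and one incoming edge, giving $2|S|\leq|S|$. By induction on the length of such a path, $x_c=1$ for all $c$. Thus $W_\Gamma$ is simply connected. It has no $3$-handles and has Euler characteristic one, so it is contractible.

The second statement follows from (\ref{formula}) and Theorems~\ref{KT}(iii) and \ref{main}(ii).
\end{proof}
\end{exm}

\begin{exm}
Let $p,q\geq2$ be coprime, and let $f=x^2+y^2+z^p+w^q$. Its link is $S^5$ \cite{Bri}, and the weighted circle action has degree $\ell=\operatorname{lcm}(2,p,q)$. If $2p>q$ and $2q>p$, the link carries a Sasaki-Einstein metric $g_{p,q}$ \cite[Thm.~1.2]{CS}. Its Reeb field is the volume minimizing one, which by symmetry gives $x$ and $y$ the same weight. So the Reeb flow is the weighted circle action.

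\begin{prop}\label{SE}
If $p,q\not\equiv\pm1\pmod 7$, then the Reeb flow of $g_{p,q}$ has infinite order in $\pi_1(\Diff(S^5))$. If $p$ and $q$ are odd, it is contractible in $\Homeo(S^5)$. Both conclusions hold for $(p,q)=(14m+3,14m+5)$, $m\geq0$.
\end{prop}

\begin{proof}
We compute $\sigma$ by Brieskorn's formula \cite{Bri}. Consider the numbers
$$1+\frac ip+\frac jq+\frac l\ell,\qquad 0<i<p,\quad 0<j<q,\quad 0<l<\ell .$$
Then $\sigma$ is the number of these lying in $(0,1)$ modulo $2$, minus the number lying in $(1,2)$ modulo $2$.

Set $u=i/p+j/q$, which is a nonintegral multiple of $1/\ell$. If $u<1$, the sum over $l$ contributes
$$(\ell u-1)-(\ell(1-u)-1)=\ell(2u-1).$$
The pairs with $u>1$ contribute the same total, by the symmetry $(i,j,l)\mapsto(p-i,q-j,\ell-l)$.

For $u<1$, the numbers $pq(1-u)$ are the $(p-1)(q-1)/2$ positive integers outside the semigroup generated by $p$ and $q$. Their sum is $(p-1)(q-1)(2pq-p-q-1)/12$ \cite{BS}. Therefore
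$$\sigma=2\ell\sum_{u<1}(2u-1)=\frac{\ell}{pq}\cdot\frac{(p^2-1)(q^2-1)}3 .$$
Since $\ell/pq$ is $1$ or $2$, $\sigma$ is prime to $7$ when $p,q\not\equiv\pm1\pmod7$.

For odd $p$ and $q$ we have $\ell=2pq$, and $\sum w_i-\ell=2(p+q)$ is even. Theorem~\ref{five}(ii) now gives both conclusions.
\end{proof}

The Reeb flow is isometric. So these examples give topologically trivial $S^5$-bundles over $S^2$ which have infinite order as smooth bundles and carry a smoothly varying Einstein metric on their fibers.
\end{exm}

\appendix
\section{Proof of Lemma \ref{faces}}

We examine the faces of $C_{2n}(E)$ in turn. The arguments for collision faces are Kontsevich's \cite{Kon}. They use only symmetries, so they remain valid for an arbitrary angular form. Special forms are needed for the other faces.

\medskip
\noindent{\it Faces at infinity.}
Suppose that the points of $B\neq\emptyset$ go to infinity. There are $m\geq3|B|/2$ edges meeting $B$. Each contributes a factor $\psi(z_j-z_i)$, where $z_i=(a_i,b_i)\in\R^3\oplus\xi$ for $i\in B$, and $z_i=0$ for $i\notin B$.

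Since $\psi$ is special near $\infty$, the product vanishes near any point where $a_i=a_j$ for one of these edges. Elsewhere it is divisible by the product of the $m$ forms $\alpha((a_j-a_i)/|a_j-a_i|)$. This product has degree $2m\geq3|B|$, and is pulled back from an open subset of the unit sphere in $(\R^3)^B$, which has dimension $3|B|-1$. So $\omega_\Gamma$ vanishes on the face.

\medskip
\noindent{\it Collision of a proper subset.}
Let $2\leq|B|<2n$, and let $\Gamma_B$ be the subgraph spanned by $B$. On this face, $\mu$ and the factors of the edges outside $\Gamma_B$ are pulled back from the configurations in which $B$ is a single point. We may therefore first integrate $\psi_{\Gamma_B}$ over $S_B(T)$. Because $\Gamma$ is connected, $\Gamma_B$ has a vertex of valence at most two. One of the following cases occurs.

(a) $\Gamma_B$ is disconnected. Translating one component relative to the others gives a local vertical vector field which is nonzero almost everywhere. It preserves the direction of every edge, so its contraction with $\psi_{\Gamma_B}$ is zero. Hence the fiber integral vanishes.

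(b) $|B|\geq3$, and $\Gamma_B$ has a univalent vertex. The same argument applies to the vector field which moves this vertex along its edge.

(c) $\Gamma_B$ has a bivalent vertex $i$, with neighbors $j$ and $l$, possibly equal. The involution $z_i\mapsto z_j+z_l-z_i$ is defined off a null set. It reverses the orientation of the fiber, since $d$ is odd. It exchanges the even degree forms $\psi(z_i-z_j)$ and $\psi(z_l-z_i)$, and so preserves $\psi_{\Gamma_B}$. Hence the fiber integral vanishes.

(d) $\Gamma_B$ is a single edge. The fiber integral is $\pm1$. What remains is the integral of $\mu$ against the form of the graph $\Gamma/B$, which has one vertex of valence four. There are six ways to distribute its four half-edges between the two points of $B$, and the resulting graphs have the same remaining integral up to sign. The signs depend only on the parity of $d$. As in dimension three \cite{KT,L1}, the six terms cancel by the IHX relation.

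\medskip
\noindent{\it Collision of all the points.}
This face is $S_{2n}(T)$ over $\check E$, and $\mu$ restricts to $\Delta^*\mu$ on it. It contributes the right hand side of (ii). This proves (ii).

\medskip
For (i), the codimension one faces of the compactification of $S_{2n}(T)$ are the collisions of proper subsets. Their contributions cancel by (a)--(d), so $\beta_n(\psi)$ is closed by Stokes' theorem.

If $\psi$ is special, then on its support $\psi_\Gamma$ is divisible by a product of $3n$ copies of $\alpha$. This product has degree $6n$. It is pulled back from an open subset of the space of nonconstant maps $\{1,\dots,2n\}\to\R^3$ modulo translations and dilations, which has dimension $6n-4$. Hence $\psi_\Gamma=0$, and $\beta_n(\psi)=0$. \qed

\end{document}
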